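\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ka}{\kappa}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\n}[1]{\Vert #1\Vert}
\newcommand{\lra}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
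\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Two-fluid Limit and Critical Velocity]{On the two-fluid limit and the critical velocity from quantum $N$-body dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35Q31, 76A25, 81V70; Secondary 35Q55, 81Q20.}
\keywords{Bose Mixture, Superfluidity, Two-fluid Euler System, Gross--Pitaevskii Scaling, Modulated Energy.}

\begin{abstract}
We consider the Schr\"odinger dynamics of a dilute mixture of two miscible Bose gases in three dimensions, with general repulsive interactions of finite range, hard spheres included. We derive the two-fluid Euler system, in which the gases stream through each other without friction. Under a polynomial relation between $N$ and $\hbar$, the densities and currents converge strongly at the rate $\hbar^2$, as long as the limiting flow is smooth and its relative velocity stays below an explicit critical value. This threshold is sharp: above it, there are well-prepared states in which the gases exchange momentum of order one in a vanishing time. The proof rests on a modulated energy-momentum functional which is coercive only near the condensate, and on a barrier argument which makes such a functional usable for the $N$-body flow.
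\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and Problems}
In a mixture of ordinary gases, collisions equalize the velocities of the components, and the hydrodynamic equations contain one velocity field. Superfluids are expected to behave differently. According to the theory of Landau \cite{Lan41} and Khalatnikov \cite{Kha57}, two interacting superfluids keep separate velocities on the hydrodynamic scale, provided that their relative speed is below a critical value. Frictionless counterflow and its breakdown have been observed in cold gases \cite{FB14,HCEH11}. It is a basic problem to deduce this behavior from the Schr\"odinger equation.

We take $N=N_1+N_2$ bosons of two species on $\T^3=(\R/\Z)^3$, with masses $m_1,m_2>0$. The wave function lies in $L^2_s(\T^{3N_1})\otimes L^2_s(\T^{3N_2})$ and solves
\begin{equation}\label{equ:N-body}
i\hbar\pa_t\Psi=H\Psi,\qquad
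H=\sum_{i=1}^N-\frac{\hbar^2}{2m_{\al(i)}}\Delta_{x_i}+\sum_{i<j}V^N_{\al(i)\al(j)}(x_i-x_j),
\end{equation}
where $\al(i)\in\{1,2\}$ is the species of particle $i$. The interactions are in the Gross--Pitaevskii scaling
\[
V^N_{\al\be}(x)=\frac{\hbar^2}{\ell^2}V_{\al\be}\Big(\frac{x}{\ell}\Big),\qquad \ell=\frac{1}{N\hbar^2}.
\]
The potentials $V_{\al\be}=V_{\be\al}:\R^3\to[0,\infty]$ are measurable, radial and compactly supported, and $H$ is defined by its quadratic form. In these units $\hbar$ is comparable to the ratio of the healing length to the size of the system, so $\hbar\to0$ is the hydrodynamic limit.

Let $\mu_{\al\be}=m_\al m_\be/(m_\al+m_\be)$, let $a_{\al\be}$ be the scattering length of $-\Delta+2\mu_{\al\be}V_{\al\be}$, and put $g_{\al\be}=2\pi a_{\al\be}/\mu_{\al\be}$. We assume that the species interact and are miscible:
\begin{equation}\label{equ:miscible}
0<\Gamma:=\frac{g_{12}^2}{g_{11}g_{22}}<1.
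\end{equation}
For $\psi=(\psi_1,\psi_2)$, the Gross--Pitaevskii energy and system are
\begin{gather}
E(\psi)=\sum_\al\frac{\hbar^2}{2m_\al}\n{\nabla\psi_\al}_{L^2}^2+I(\psi),\qquad I(\psi)=\frac12\sum_{\al,\be}g_{\al\be}\int|\psi_\al|^2|\psi_\be|^2,\notag\\
i\hbar\pa_t\psi_\al=E'(\psi)_\al:=-\frac{\hbar^2}{2m_\al}\Delta\psi_\al+\sum_\be g_{\al\be}|\psi_\be|^2\psi_\al.\label{equ:GP}
\end{gather}

For one species and fixed $\hbar$, equation \eqref{equ:GP} was derived by Erd\H{o}s, Schlein and Yau \cite{ESY09,ESY10}. Convergence rates were obtained in \cite{BdOS15,BS19,Pic15}, and mixtures were considered in \cite{Olg17}. The constants in these rates grow at least exponentially in the microscopic time $t/\hbar$.

For the joint limit $N\to\infty$, $\hbar\to0$, Golse and Paul \cite{GP22} derived the pressureless Euler--Poisson system, and Chen, Shen, Wu and Zhang \cite{CSWZ24} derived the compressible Euler equations. Chen, Shen and Zhang \cite{CSZ23} reached a polynomial relation between $N$ and $\hbar$ for all $\delta$-type scalings below the Gross--Pitaevskii one. Chong, Shen and Zhang \cite{ChSZ24} treated regimes in which the scattering length appears. Each of these limits has a single velocity.

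At the level of \eqref{equ:GP}, semiclassical limits with a common velocity were studied by Lin and Zhang \cite{LZ06}. Distinct velocities were treated by Bridges, Kostianko and Schneider \cite{BKS20}, in one dimension and for Gevrey data. The linear instability of fast counterflow is known in the physics literature \cite{ARSC15,LCLC01}.

To our knowledge, the following problems have remained open.
\begin{enumerate}
\item Derive fluid equations with two different velocities from \eqref{equ:N-body}. The usual modulated energy does not close here. Its derivative contains the mutual friction
\begin{equation}\label{equ:friction term}
g_{12}\int r_1\,(u_1-u_2)\cdot\nabla r_2,
\end{equation}
where $r_\al$ is the error in the density of species $\al$. The energy controls $r_\al$ uniformly in $\hbar$ only in $L^2$.
\item Identify the critical velocity of the $N$-body system, by proving that friction is absent below it and occurs above it.
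\item Do so for general repulsive interactions, without taking $N$ exponentially large in $1/\hbar$.
\end{enumerate}
We solve these three problems in this paper.

\subsection{Statement of the Main Theorems}
Let $\gamma_{N,\al}$ be the one-particle density matrix of species $\al$, normalized by $\Tr\gamma_{N,\al}=N_\al/N$. The quantum density and current are
\[
\rho_{N,\al}(x)=\gamma_{N,\al}(x;x),\qquad J_{N,\al}(x)=\frac{\hbar}{m_\al}\im\nabla_x\gamma_{N,\al}(x;x')\big|_{x'=x}.
\]
The limiting equations form the two-fluid Euler system
\begin{equation}\label{equ:euler}
\left\{
\begin{aligned}
&\pa_t\rho_\al+\dv(\rho_\al u_\al)=0,\\
&\pa_tS_\al+\frac{m_\al}{2}|u_\al|^2+\sum_\be g_{\al\be}\rho_\be=0,\qquad m_\al u_\al=\nabla S_\al.
\end{aligned}
\right.
\end{equation}
We allow circulation: $S_\al-\mathbf k_\al\cdot x$ is periodic for some $\mathbf k_\al\in\R^3$. Accordingly, $\hbar$ ranges over the values with $\mathbf k_\al\in2\pi\hbar\Z^3$. With the sound speeds $c_\al=(g_{\al\al}\rho_\al/m_\al)^{1/2}$, the critical velocity is
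\begin{equation}\label{equ:critical}
c_*(\rho_1,\rho_2)=\max\big\{c_1s_1+c_2s_2:\ s_1,s_2\in[0,1],\ (1-s_1^2)(1-s_2^2)\geq\Gamma\big\}.
\end{equation}
By \eqref{equ:miscible}, $0<c_*<c_1+c_2$.

\begin{theorem}\label{thm:main}
There is an absolute constant $K$ with the following property. Let $(\rho,S)$ be a smooth solution of \eqref{equ:euler} on $[0,T_0]\times\T^3$ such that $\rho_\al>0$, $\int(\rho_1+\rho_2)=1$, and
\begin{equation}\label{equ:subcritical}
|u_1-u_2|<c_*(\rho_1,\rho_2)\quad\text{on }[0,T_0]\times\T^3.
\end{equation}
Put $\phi^{in}_\al=\sqrt{\rho_\al(0)}\,e^{iS_\al(0)/\hbar}$. Suppose that $\Psi(0)$ is normalized and satisfies:

$(a)$ each species is condensed, $\Tr\big|\gamma_{N,\al}(0)-|\phi^{in}_\al\rangle\langle\phi^{in}_\al|\big|\leq\hbar^K$;

$(b)$ the energy obeys $N^{-1}\lra{\Psi(0),H\Psi(0)}\leq E(\phi^{in})+\hbar^K$.

\noindent Then, for all sufficiently small $\hbar$, all $N\geq\hbar^{-K}$ and $\al=1,2$,
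\begin{equation}\label{equ:main estimate}
\n{\rho_{N,\al}-\rho_\al}_{L^\infty([0,T_0];L^2)}+\n{J_{N,\al}-\rho_\al u_\al}_{L^\infty([0,T_0];L^1)}\leq C\hbar^2,
\end{equation}
where $C$ is independent of $N$ and $\hbar$.
\end{theorem}

States satisfying $(a)$ and $(b)$ are constructed in Appendix \ref{section:data}. The second theorem shows that $c_*$ cannot be increased in \eqref{equ:subcritical}, however large $K$ is.

\begin{theorem}\label{thm:friction}
Let $(\rho,u)$ be a constant solution of \eqref{equ:euler} with $\rho_\al>0$, $\rho_1+\rho_2=1$, $m_\al u_\al\in2\pi\mathbb Q^3$ and $|u_1-u_2|>c_*(\rho_1,\rho_2)$. There is $c>0$ such that, for every $K\geq1$, the following holds with suitable $K'\geq K$ and $C$. Along a sequence $\hbar\to0$, and for all $N\geq\hbar^{-K'}$, there are data satisfying $(a)$, $(b)$ and a time $t_\hbar\leq C\hbar|\log\hbar|$ such that
\[
\Big|\int_{\T^3}J_{N,1}(t_\hbar,x)\,dx-\rho_1u_1\Big|\geq c.
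\]
\end{theorem}

Compared with the earlier derivations of fluid equations, the new features are these.
\begin{enumerate}
\item The limit has two velocities, whose difference is of order one. Apart from the borderline case, \eqref{equ:subcritical} is the whole region in which \eqref{equ:euler} is hyperbolic; see Lemma \ref{lemma:critical}.
\item The relation between $N$ and $\hbar$ is polynomial in the Gross--Pitaevskii scaling. The potentials need not be small, smooth or finite.
\item Only the mean energy of the data is constrained. No bound on $\lra{H^2}$ is assumed.
\end{enumerate}
The exponent $K$ given by the proof is large, and we do not optimize it. We make no claim about the limit $\hbar\to0$ at a fixed gas parameter $N\ell^3$.

\subsection{Outline of the Proof}
Let $\phi$ be a WKB solution of \eqref{equ:GP} built on $(\rho,S)$.\smallskip

\textbf{Step 1. A modulated energy-momentum functional.} Under \eqref{equ:subcritical} there is a velocity field $v(t,x)$ in whose frame all small excitations have positive energy. This is a local form of Landau's criterion. In Section \ref{section:modulated} we modulate the energy by the total momentum along $v$, as in the energy-momentum method of stability theory \cite{GSS90}. The total momentum does not feel the friction \eqref{equ:friction term}. The resulting functional is coercive, and obeys a Gronwall inequality, in a polynomially small neighborhood of $\phi$.

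\textbf{Step 2. Removal of the singular potential.} In Section \ref{section:two-body} the conserved quantity $\lra{H^2}$ is used to trade $NV^N$ for a slowly varying potential at a polynomial cost. This way of treating the interaction in a modulated energy argument is due to Chen, Shen and Zhang \cite{CSZ23}. The two-body estimate behind it is a variant of one in \cite{ESY09}. Our version is uniform in the height of the potential.

\textbf{Step 3. Passage to a random field.} Since the functional of Step 1 is only locally coercive, we cannot simply take its expectation. In Section \ref{section:husimi} we describe the low Fourier modes of $\Psi(t)$ by a random field $\psi$ distributed according to the Husimi measure; see \cite{AN08,LNR15} for such measures in mean-field problems. We show that its law is transported by \eqref{equ:GP} up to a small error. We also show that a spectral bound on $H$ bounds $E(\psi)$ with high probability.

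\textbf{Step 4. The barrier argument.} In Section \ref{section:convergence} we test the transport equation with a bounded cutoff of the functional of Step 1. This shows that $\psi$ is unlikely to leave the region of coercivity, and gives Theorem \ref{thm:main}. In Section \ref{section:friction} we apply the same result to an unstable solution of \eqref{equ:GP} and obtain Theorem \ref{thm:friction}.\smallskip

Inner products are antilinear in the first slot, and $\n{\cdot}$ is the Hilbert space norm. The projection onto frequencies of size at most $\ka$ is $\Pi_\ka$. Implicit constants are independent of $N$ and $\hbar$, and $\hbar$ is always sufficiently small. We write $O(\hbar^\infty)$ for a quantity which is $O(\hbar^j)$ for every $j$.

\section{The Modulated Energy-Momentum Functional and Its Evolution}\label{section:modulated}

This section concerns only \eqref{equ:GP} and \eqref{equ:euler}. For a real functional $F$ we write $F'=\pa F/\pa\ol\psi$, so that $dF(\psi)\eta=2\re\lra{F'(\psi),\eta}$. Its derivative along \eqref{equ:GP} is
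\begin{equation}\label{equ:D}
\cD F=\pa_tF-\frac2\hbar\im\lra{E'(\psi),F'(\psi)}.
\end{equation}

\subsection{The Critical Velocity and the WKB Solution}
For $v\in\R^3$, define a quadratic form in $(r,p)\in\R^2\times(\R^3)^2$ by
\[
q(r,p)=\frac12\sum_{\al,\be}g_{\al\be}r_\al r_\be+\sum_\al\Big(r_\al(u_\al-v)\cdot p_\al+\frac{\rho_\al}{2m_\al}|p_\al|^2\Big).
\]
The characteristic speeds $\lambda$ of \eqref{equ:euler} in a unit direction $\mathbf e$ solve
\begin{equation}\label{equ:characteristic}
\big((\lambda-u_1\cdot\mathbf e)^2-c_1^2\big)\big((\lambda-u_2\cdot\mathbf e)^2-c_2^2\big)=\Gamma c_1^2c_2^2.
\end{equation}

\begin{lemma}\label{lemma:critical}
$(i)$ Under \eqref{equ:subcritical}, there is a smooth field $v$ on $[0,T_0]\times\T^3$ for which $q$ is uniformly positive definite.

$(ii)$ If $|u_1-u_2|>c_*$, then \eqref{equ:characteristic} has a nonreal root for some $\mathbf e$.
\end{lemma}
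\begin{proof}
$(i)$ Minimizing in $p$, we see that $q$ is positive definite if
\[
|u_\al-v|<c_\al\quad(\al=1,2),\qquad\prod_\al\big(1-|u_\al-v|^2/c_\al^2\big)>\Gamma.
\]
At a given point, let $(s_1,s_2)$ be a maximizer in \eqref{equ:critical} and let $\vartheta=|u_1-u_2|/c_*<1$. The point $v$ of the segment $[u_1,u_2]$ with $|u_\al-v|=\vartheta c_\al s_\al$ satisfies these inequalities, and it also does so at nearby $(t,x)$. As $q$ is affine in $v$, a partition of unity gives the required field.

$(ii)$ Choose $\mathbf e$ with $c_*<(u_1-u_2)\cdot\mathbf e<c_1+c_2$. The two intervals $|\lambda-u_\al\cdot\mathbf e|\leq c_\al$ then overlap. On their intersection the left side of \eqref{equ:characteristic} is smaller than $\Gamma c_1^2c_2^2$, since otherwise $s_\al=|\lambda-u_\al\cdot\mathbf e|/c_\al$ would contradict \eqref{equ:critical}. On the rest of their union it is nonpositive. On each of the two remaining half-lines it has nonzero derivative. So the quartic has exactly two real roots, and both are simple.
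\end{proof}

\begin{lemma}\label{lemma:WKB}
Under the assumptions of Theorem \ref{thm:main}, there is $(\rho^\hbar,S^\hbar)=(\rho,S)+O(\hbar^2)$, equal to $(\rho,S)$ at $t=0$ and with periodic corrections, such that
\begin{equation}\label{equ:madelung}
\begin{aligned}
&\pa_t\rho^\hbar_\al+m_\al^{-1}\dv(\rho^\hbar_\al\nabla S^\hbar_\al)=O(\hbar^\infty),\\
&\pa_tS^\hbar_\al+\frac{|\nabla S^\hbar_\al|^2}{2m_\al}+\sum_\be g_{\al\be}\rho^\hbar_\be-\frac{\hbar^2}{2m_\al}\frac{\Delta\sqrt{\rho_\al^\hbar}}{\sqrt{\rho_\al^\hbar}}=O(\hbar^\infty).
\end{aligned}
\end{equation}
All these bounds hold in $C^\infty([0,T_0]\times\T^3)$.
\end{lemma}
\begin{proof}
We expand in powers of $\hbar^2$. Each order is a linear system
\[
\pa_tr_\al+\dv\Big(r_\al u_\al+\frac{\rho_\al}{m_\al}\nabla s_\al\Big)=A_\al,\qquad
\pa_ts_\al+u_\al\cdot\nabla s_\al+\sum_\be g_{\al\be}r_\be=B_\al,
\]
with zero data and with smooth periodic sources determined by the lower orders. Let $(\mathcal L_vp)_i=v\cdot\nabla p_i+\pa_iv\cdot p$ be the Lie derivative of a one-form, and consider
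\[
\pa_tr_\al+\dv(vr_\al)+\dv(\pa_{p_\al}q)=A_\al,\qquad
\pa_tp_\al+\mathcal L_vp_\al+\nabla(\pa_{r_\al}q)=\nabla B_\al.
\]
Multiplication by the Hessian of $q$ makes this system symmetric hyperbolic. Hence it has a smooth solution on $[0,T_0]$ with zero data. The two-form $dp_\al$ is transported by $v$, so it vanishes. Therefore $\mathcal L_vp_\al=\nabla(v\cdot p_\al)$, and
\[
\pa_tp_\al=\nabla\Big(B_\al-u_\al\cdot p_\al-\sum_\be g_{\al\be}r_\be\Big).
\]
The time integral $s_\al$ of the bracket satisfies $\nabla s_\al=p_\al$ and solves the original system. Borel summation of the formal series gives the lemma.
\end{proof}

\subsection{The Quadratic Functional}
Around a bounded function $\phi(t)$ we expand
\[
E(\phi+\eta)=E(\phi)+2\re\lra{E'(\phi),\eta}+E_2(\eta)+E_3(\eta),
\]
where the quadratic part is
\[
E_2(\eta)=\sum_\al\frac{\hbar^2}{2m_\al}\n{\nabla\eta_\al}^2+\sum_{\al,\be}g_{\al\be}\int\Big(|\phi_\be|^2|\eta_\al|^2+2\re(\ol{\phi_\al}\eta_\al)\re(\ol{\phi_\be}\eta_\be)\Big).
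\]
The remainder $E_3$ consists of a cubic term and a nonnegative quartic term, so
\begin{equation}\label{equ:E3}
E_3(\eta)\geq-C\n{\eta}_{L^3}^3\geq-C\n{\eta}\,\n{\eta}_{H^1}^2.
\end{equation}
For a time-dependent quadratic form $Q$, let $\dot Q$ denote its derivative along the linearized equation $i\hbar\pa_t\eta=E_2'(\eta)$. The next definition lists all that the many-body argument needs from $\phi$.

\begin{definition}\label{def:stable}
Let $n\geq2$. A family $\phi=\phi^\hbar$ on $[0,T]\times\T^3$, with $T=T(\hbar)\lesssim1$, is \emph{$n$-stable} if the following hold.
\begin{enumerate}
\item We have $|\nabla_{t,x}^j\phi|\leq C_j\hbar^{-j}$ for all $j\geq0$, $\n{\phi_\al}\gtrsim1$, and $i\hbar\pa_t\phi-E'(\phi)=O(\hbar^\infty)$ in $C^\infty$.
\item Let $\Pi=\Pi_{\hbar^{-n}}$. There are $\lambda=\lambda(\hbar)\geq0$ and self-adjoint operators $\Theta(t)=\Pi\Theta(t)\Pi$, of class $C^1$ in $t$ and acting on each species separately, such that
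\[
\n{\Theta}+\n{\pa_t\Theta}+\lambda+e^{\lambda T}\leq\hbar^{-n},
\]
and such that $Q(\eta)=E_2(\eta)+\lra{\eta,\Theta\eta}$ satisfies, for all smooth $\eta$,
\[
Q(\eta)\geq\hbar^n\n{\eta}_{H^1}^2,\qquad\dot Q(\eta)\leq\lambda Q(\eta).
\]
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:stable}
The function $\phi_\al=\sqrt{\rho^\hbar_\al}\,e^{iS^\hbar_\al/\hbar}$ is $10$-stable on $[0,T_0]$.
\end{proposition}
\begin{proof}
Condition (1) follows from Lemma \ref{lemma:WKB}. In this proof $\rho,S,u$ denote the corrected quantities, for which $q$ is still uniformly positive. Write $\eta_\al=\phi_\al\xi_\al$ and $\xi=\xi^R+i\xi^I$, and set
\[
[\eta]^2=\n{\xi^R}^2+\hbar^2\n{\xi}_{H^1}^2,\qquad\text{so that}\quad\n{\eta}_{H^1}\lesssim\hbar^{-2}[\eta].
\]
It suffices to find $\Theta$, with the required norm bounds, such that $Q\simeq[\eta]^2$ and $|\dot Q|\lesssim[\eta]^2$.

\emph{Coercivity.} With $v$ from Lemma \ref{lemma:critical}, let
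\[
P=-i\hbar\big(v\cdot\nabla+\tfrac12\dv v\big),\qquad\nu_\al=-(\pa_t+v\cdot\nabla)S_\al,\qquad Q_0(\eta)=E_2(\eta)-\lra{\eta,(P+\nu)\eta}.
\]
For each species,
\begin{align*}
\frac{\hbar^2}{2m}\n{\nabla\eta}^2&=\int\rho\Big[\frac{\hbar^2}{2m}|\nabla\xi|^2+\hbar u\cdot\im(\ol\xi\nabla\xi)+\Big(\frac m2|u|^2-\frac{\hbar^2\Delta\sqrt\rho}{2m\sqrt\rho}\Big)|\xi|^2\Big],\\
\lra{\eta,(P+\nu)\eta}&=\int\rho\big[\hbar v\cdot\im(\ol\xi\nabla\xi)-\pa_tS\,|\xi|^2\big].
\end{align*}
By \eqref{equ:madelung}, the total coefficient of $|\xi_\al|^2$ in $Q_0$ is $O(\hbar^\infty)$. We insert $\im(\ol\xi\nabla\xi)=\xi^R\nabla\xi^I-\xi^I\nabla\xi^R$ and integrate the second term by parts. This gives
\begin{align}\label{equ:Q0}
Q_0(\eta)={}&\int q(2\rho\xi^R,\hbar\nabla\xi^I)\\
&+\sum_\al\int\Big[\frac{\hbar^2\rho_\al}{2m_\al}|\nabla\xi_\al^R|^2+\hbar\dv\big(\rho_\al(u_\al-v)\big)\xi^R_\al\xi^I_\al+O(\hbar^\infty)|\xi_\al|^2\Big].\notag
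\end{align}
By Young's inequality, $Q_1=Q_0+B\hbar^2\n{\eta}^2\simeq[\eta]^2$ for a large fixed $B$.

\emph{Evolution.} The linearized equation can be written as
\[
(i\hbar\pa_t-P-\nu)\eta=Q_0'(\eta).
\]
The right side does not contribute to $\dot Q_0$, because $\re\lra{Q_0',iQ_0'}=0$. We may therefore compute $\dot Q_0$ as if the right side were zero, that is, as if
\[
(\pa_t+v\cdot\nabla)\xi_\al=-\tfrac12\big((\pa_t+v\cdot\nabla)\log\rho_\al+\dv v\big)\xi_\al.
\]
This equation has real coefficients. Hence $X=(\xi^R,\hbar\xi^I,\hbar\nabla\xi^R,\hbar\nabla\xi^I)$ satisfies $|(\pa_t+v\cdot\nabla)X|\lesssim|X|$. The integrand of \eqref{equ:Q0} is a quadratic form in $X$ with coefficients bounded in $C^1$, so $|\dot Q_0|\lesssim[\eta]^2$. Along the linearized equation we also have
\[
\hbar^2\frac{d}{dt}\n{\eta}^2=-4\hbar\sum_{\al,\be}g_{\al\be}\int\rho_\al\rho_\be\xi^I_\al\xi^R_\be.
\]
Thus $|\dot Q_1|\lesssim[\eta]^2$.

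\emph{Frequency cutoff.} Let $\Pi=\Pi_{\hbar^{-10}}$, $\Theta_1=B\hbar^2-P-\nu$ and $\Theta=\Pi\Theta_1\Pi$. Then $\n\Theta+\n{\pa_t\Theta}\lesssim\hbar^{-9}$. Writing $Z(A)=\Pi A\Pi-A$, we have $Q=Q_1+\lra{\eta,Z(\Theta_1)\eta}$. If $A$ is a differential operator of order at most one with coefficients bounded in $C^1$, then
\begin{equation}\label{equ:Z}
|\lra{\tilde\eta,Z(A)\eta}|\lesssim\hbar^{10}\n{\tilde\eta}_{H^1}\n{\eta}_{H^1}.
\end{equation}
In particular $Q\simeq[\eta]^2$.

Let $W\eta$ be the potential part of $E_2'(\eta)$, so that $\n{W\eta}_{H^1}\lesssim\hbar^{-1}\n\eta_{H^1}$. We have
\[
\dot Q-\dot Q_1=\Big\langle\eta,Z\Big(\pa_t\Theta_1-\frac{i\hbar}{2m}[\Delta,\Theta_1]\Big)\eta\Big\rangle-\frac2\hbar\im\lra{W\eta,Z(\Theta_1)\eta}.
\]
By \eqref{equ:Z}, all terms are $O([\eta]^2)$, except possibly the second order part of the commutator. That part has the form $\lra{\hbar\nabla\eta,Z(A)\hbar\nabla\eta}$, where $A$ is a smooth matrix function independent of $\hbar$. Split $\hbar\nabla\eta=\eta_a+\eta_b$, with $\eta_a=\hbar\phi\nabla\xi$ and $\eta_b=\hbar\xi\nabla\phi$. Then $\n{\eta_a}\lesssim[\eta]$, $\n{\eta_b}_{H^1}\lesssim\hbar^{-2}[\eta]$, and
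\[
\n{Z(A)\eta_b}+\n{Z(A)^*\eta_b}\lesssim\hbar^{10}\n{\eta_b}_{H^1}.
\]
Since $Z(A)$ is uniformly bounded on $L^2$, this part is also $O([\eta]^2)$.
\end{proof}

\subsection{The Nonlinear Functional}
Let $\phi$ be any $n$-stable family. For $\theta\in\R^2$ we write $e^{i\theta}\psi=(e^{i\theta_1}\psi_1,e^{i\theta_2}\psi_2)$ and
\[
\dist_t(\psi)=\min_\theta\n{\psi-e^{i\theta}\phi(t)}.
\]
Condition (1) of Definition \ref{def:stable} implies
\begin{equation}\label{equ:E lower}
E(\phi(t))=E(\phi(0))+O(\hbar^\infty),\qquad E(\psi)\geq E(\phi(t))-C\dist_t(\psi).
\end{equation}
For the second bound, we use convexity and $\hbar^2\n{\Delta\phi}\lesssim1$ in the kinetic energy. In the interaction we use the pointwise inequality $|\psi_\al\psi_\be|^2\geq|\phi_\al\phi_\be|^2-C|\psi-\phi|$.

Set $\cK(\psi)=E(\psi)+\lra{\psi,\Theta\psi}$ and $\zeta=\Pi\cK'(\phi)$. Given a number $e$, the modulated energy-momentum functional is
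\begin{equation}\label{equ:M}
\cM(t,\psi)=e+\lra{\psi,\Theta\psi}-2\sum_\al|\lra{\zeta_\al,\psi_\al}|+2\re\lra{\zeta,\phi}-\cK(\phi).
\end{equation}
The number $e$ stands in for the conserved energy. Consequently $\cM$ depends only on $\Pi\psi$. It is invariant under $\psi\mapsto e^{i\theta}\psi$, and $\cM(t,\phi)\leq e-E(\phi)$.

\begin{lemma}\label{lemma:M}
There is $n_1\geq n$, depending only on $n$, such that the following holds with $\ve=\hbar^{n_1}$. On the set $\{\dist_t(\psi)\leq3\ve\}$, the derivative $\pa_t\cM$ and the first two derivatives of $\cM$ in $\psi\in L^2$ are bounded by $\hbar^{-C(n)}$. If $\psi$ is a smooth point of this set and $E(\psi)\leq e$, then $\psi=e^{i\theta}(\phi+\eta)$ with
\begin{equation}\label{equ:M coercive}
\cM(t,\psi)\geq\tfrac12\hbar^n\n\eta_{H^1}^2-O(\hbar^\infty).
\end{equation}
If in addition $\n\eta_{H^1}\leq\ve$, then
\begin{equation}\label{equ:M gronwall}
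\cD\cM(t,\psi)\leq(2\lambda+2)\cM(t,\psi)+O(\hbar^\infty).
\end{equation}
\end{lemma}
\begin{proof}
In this proof, exponents denoted by $C$ depend only on $n$. Since $n\geq2$, we have $\cK'(\phi)-\zeta=O(\hbar^\infty)$ in $C^\infty$. Let
\[
L(\psi)=\cK(\psi)-\cK(\phi)-2\re\lra{\zeta,\psi-\phi}.
\]
Then
\begin{equation}\label{equ:L}
L(\phi+\eta)=Q(\eta)+E_3(\eta)+2\re\lra{\cK'(\phi)-\zeta,\eta}.
\end{equation}

Expand the identity $\cK(e^{i\theta}\phi)=\cK(\phi)$ to second order in $\theta_\al$. It shows that $\lra{\cK'(\phi)_\al,\phi_\al}$ is real and equals the value of $Q$ at the vector whose only nonzero component is $i\phi_\al$. This value is at least $c\hbar^n$, while $\n\zeta\lesssim\hbar^{-n}$. So if $n_1$ is large and $\dist_t(\psi)\leq3\ve$, then $|\lra{\zeta_\al,\psi_\al}|\gtrsim\hbar^n$. The derivative bounds follow. Moreover, the choice $\theta_\al=\arg\lra{\zeta_\al,\psi_\al}$ gives $\n\eta\leq\hbar^{-C}\ve$ and
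\[
\cM(t,\psi)=e-E(\psi)+L(\phi+\eta).
\]
By \eqref{equ:E3} and \eqref{equ:L}, for $n_1$ large and $E(\psi)\leq e$,
\begin{equation}\label{equ:M and Q}
\cM(t,\psi)\geq\tfrac12Q(\eta)-O(\hbar^\infty).
\end{equation}
This proves \eqref{equ:M coercive}.

The system \eqref{equ:GP} commutes with $e^{i\theta}$, the functions $|s|$ and $\re s$ have the same differential at $s>0$, and $\cD E=0$. Therefore
\[
\cD\cM(t,\psi)=\cD(L-E)(\phi+\eta)=\cD L(\phi+\eta).
\]
The gradient of $L-E$ at $\psi$ is $\Theta\psi-\zeta$, which lies in the range of $\Pi$. So the middle expression is a polynomial of degree at most four in $\eta$, whose part of degree $j$ is bounded by $\hbar^{-C}\n\eta_{H^1}^j$. We compute the parts of degree at most two from the last expression. By \eqref{equ:L} and condition (1) of Definition \ref{def:stable}, they add up to $\dot Q(\eta)+O(\hbar^\infty)$ when $\n\eta_{H^1}\leq1$. Hence, for $\n\eta_{H^1}\leq\ve$,
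\[
\cD\cM\leq\lambda Q(\eta)+\hbar^{-C}\n\eta_{H^1}^3+O(\hbar^\infty)\leq(\lambda+1)Q(\eta)+O(\hbar^\infty).
\]
Together with \eqref{equ:M and Q}, this is \eqref{equ:M gronwall}.
\end{proof}

\section{Two-Body Estimate and Removal of the Singular Potential}\label{section:two-body}

We now fix the scales of the many-body argument. For an exponent $M\geq10$, chosen in Section \ref{section:convergence}, let
\begin{equation}\label{equ:scales}
\delta=\hbar^M,\qquad\ka=\delta^{-32},\qquad R=\ka^{-100},\qquad\ka'=R^{-4},\qquad N\geq(\ka')^{10}.
\end{equation}
In particular $\hbar^{-2}\leq\ka^{1/160}$.

In Sections \ref{section:two-body} and \ref{section:husimi}, each $V_{\al\be}$ is replaced by $\min\{V_{\al\be},j\}$. The scattering lengths converge as $j\to\infty$, and we take $j$ so large that the new coupling constants differ from $g_{\al\be}$ by at most $R$. The functional $E$ keeps the original constants. No estimate will depend on $j$.

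Let $b_x$ be $N^{-1/2}$ times the annihilation operator on the Fock space over $L^2(\T^3;\mathbb C^2)$. From now on the variable $x$ carries a species label, which is summed in $\int dx$ and determines the indices of $m$, $\mu$ and the pair functions. Then
\[
\frac HN=\int\frac{\hbar^2}{2m}\nabla b_x^*\cdot\nabla b_x\,dx+\frac N2\iint V^N(x-y)b_x^*b_y^*b_yb_x\,dxdy.
\]
A normalized $N$-particle vector $\Psi$ is called \emph{admissible} if $\n{H\Psi}\lesssim N$.

\begin{lemma}\label{lemma:two-body}
If $\Psi$ is admissible, then
\[
\iint\big\|\big(\hbar^2\nabla_x\cdot\nabla_y+2\mu V^N(x-y)\big)b_xb_y\Psi\big\|^2dxdy\lesssim1.
\]
\end{lemma}
\begin{proof}
We label masses and potentials by particles and put $p_i=-i\hbar\nabla_{x_i}$. Then $H=\sum_iT_i/(2m_i)$, where
\[
T_i=p_i^2+\sum_{k\neq i}A_{ik},\qquad A_{ik}=2\mu_{ik}V^N_{ik}(x_i-x_k)\geq0.
\]
Let $i\neq j$. For $k\neq i,j$, the function $A_{ik}$ commutes with $p_j$, and $A_{jk}$ commutes with $p_i$. These terms contribute nonnegatively to $\re\lra{T_i\Psi,T_j\Psi}$. Hence
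\begin{align*}
\re\lra{T_i\Psi,T_j\Psi}\geq{}&\re\lra{(p_i^2+A_{ij})\Psi,(p_j^2+A_{ij})\Psi}\\
={}&\n{(p_i\cdot p_j-A_{ij})\Psi}^2+\big(\lra{p_i^2\Psi,p_j^2\Psi}-\n{p_i\cdot p_j\Psi}^2\big)\\
&+\re\lra{A_{ij}\Psi,(p_i+p_j)^2\Psi}.
\end{align*}
The second term is nonnegative by the Fourier transform. The third is nonnegative because $A_{ij}$ commutes with $p_i+p_j$. Summing over $i\neq j$ gives
\[
\sum_{i\neq j}\n{(p_i\cdot p_j-A_{ij})\Psi}^2\lesssim\n{H\Psi}^2\lesssim N^2,
\]
which is the claim.
\end{proof}

For each pair of species, let $f_0$ solve $(-\Delta+2\mu V)f_0=0$ with $f_0\to1$ at infinity. This function is radial and nondecreasing, and $0\leq1-f_0\leq\min\{1,a/|x|\}$. Outside a ball containing the support of $V$, we have $f_0=1-a/|x|$; see \cite[Appendix C]{LSSY05}. Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Define
\begin{equation}\label{equ:f}
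w(x)=\big(1-f_0(x/\ell)\big)\chi(|x|/R),\qquad f=1-w,\qquad U=N\Big(-\frac{\hbar^2}{2\mu}\Delta+V^N\Big)f.
\end{equation}
Explicitly, $U=\frac{a}{2\mu}\Delta\big((\chi(|x|/R)-1)/|x|\big)$, which is supported in $R\leq|x|\leq2R$. Therefore
\begin{equation}\label{equ:U}
\begin{gathered}
|U|\lesssim R^{-3},\qquad\n U_{L^1}\lesssim1,\qquad\int U=g+O(R),\\
N\int\Big(\frac{\hbar^2}{2\mu}|\nabla f|^2+V^Nf^2\Big)=\int Uf=g+O(R+\ell/R).
\end{gathered}
\end{equation}
Since $w$ is radially nonincreasing and $w\lesssim\ell/|x|$, we also have
\begin{equation}\label{equ:w}
N\n w_{L^2}\lesssim\hbar^{-2}R^{1/2},\qquad N\n{\nabla w}_{L^1}\lesssim\hbar^{-2}R.
\end{equation}

For a vector-valued function $\Phi(x,y)$, let $\n\Phi_*$ be the supremum over $r\in\T^3$ of the $L^2_y$ norms of $\Phi$, $\nabla_x\Phi$, $\nabla_x^2\Phi$ and $\nabla_y\Phi$, evaluated at $(y+r,y)$.

\begin{proposition}\label{prop:replacement}
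If $\Psi$ is admissible, then
\[
\Big|\iint(NV^N-U)(x-y)\lra{b_xb_y\Psi,\Phi(x,y)}\,dxdy\Big|\lesssim\hbar^{-2}R^{1/2}\n\Phi_*.
\]
\end{proposition}
\begin{proof}
By \eqref{equ:f},
\[
(NV^N-U)\Phi=\frac N{2\mu}\Big[(-\hbar^2\Delta_x+2\mu V^N)(w\Phi)+2\hbar^2\dv_x(w\nabla_x\Phi)-\hbar^2w\Delta_x\Phi\Big].
\]
Put $\Psi_2=b_xb_y\Psi$ and $\nabla_+=\nabla_x+\nabla_y$, and let $\Xi$ be the function estimated in Lemma \ref{lemma:two-body}. Then
\[
(-\hbar^2\Delta_x+2\mu V^N)\Psi_2=\Xi-\hbar^2\nabla_x\cdot\nabla_+\Psi_2.
\]
As $\nabla_+$ commutes with $w(x-y)$, the integral to be estimated equals
\[
\iint\frac{Nw}{2\mu}\Big[\lra{\Xi,\Phi}+\hbar^2\lra{\nabla_x\Psi_2,\nabla_+\Phi-2\nabla_x\Phi}-\hbar^2\lra{\Psi_2,\Delta_x\Phi}\Big]dxdy.
\]
The functions $\Xi$, $\hbar\nabla_x\Psi_2$ and $\Psi_2$ are bounded in $L^2_{x,y}$. We conclude by the Cauchy--Schwarz inequality and \eqref{equ:w}.
\end{proof}

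\section{Functional Inequalities for the Husimi Measure}\label{section:husimi}

\subsection{The Random Field}
Let $e_1,\dots,e_D$ be the Fourier basis of the range of $\Pi_{\ka'}$, so that $D\lesssim(\ka')^3$, and let $b_j=\int\ol{e_j(x)}b_x\,dx$. We adjoin an auxiliary Fock space with $D$ modes $\tilde b_j$, normalized by $[\tilde b_j,\tilde b_k^*]=\delta_{jk}/N$, and we identify $\Psi$ with its tensor product with the auxiliary vacuum. Set
\[
z_j=b_j+\tilde b_j^*,\qquad z(x)=\sum_jz_je_j(x),\qquad\psi=\Pi_\ka z.
\]
The real and imaginary parts of the $z_j$ are commuting field operators. They thus have a joint spectral measure in the state $\Psi$, which is the Husimi measure. We regard $z$ and $\psi$ as random fields, and write $\PP$ and $\EE$ for the corresponding probability and expectation. Functions of $z$ are also viewed as operators.

\begin{lemma}\label{lemma:z}
Let $\Psi$ be a normalized $N$-particle vector with $\lra{\Psi,H\Psi}\lesssim N$. Then $\EE\n z^{2k}\leq C_k$ for every $k$, $\EE\n z_{H^1}^2\lesssim\hbar^{-2}$, and
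\begin{gather}
\n{(b_x-z(x))\Psi}_{L^2_x}+\n{(b_xb_y-z(x)z(y))\Psi}_{L^2_{x,y}}\lesssim\ka R^4,\label{equ:b to z}\\
\n{(b_x-\psi(x))\Psi}_{L^2_x}\lesssim\ka^{-1/2}.\label{equ:b to psi}
\end{gather}
\end{lemma}
\begin{proof}
We have $z(x)=b_x-b_x^>+\tilde b^*_x$, where $b^>_x$ contains the frequencies above $\ka'$ and $\tilde b^*_x=\sum_je_j(x)\tilde b_j^*$. The three terms commute, and $\n{b_x^>\Psi}_{L^2_x}\lesssim(\hbar\ka')^{-1}$. If $\Phi$ has at most $N$ particles and at most $k$ auxiliary particles, then
\[
\n{b_x\Phi}_{L^2_x}\leq\n\Phi,\qquad\n{\tilde b^*_x\Phi}_{L^2_x}^2\leq\frac{D+k}N\n\Phi^2.
\]
These bounds and \eqref{equ:scales} give \eqref{equ:b to z}. They also bound $\EE\n z^{2k}=\n{z(x_1)\cdots z(x_k)\Psi}_{L^2}^2$. In the same way, $\EE\n{\nabla z}^2\lesssim\hbar^{-2}+(\ka')^2D/N$. Finally, \eqref{equ:b to psi} follows from $\n{z-\psi}\lesssim\ka^{-1}\n z_{H^1}$.
\end{proof}

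\subsection{Evolution of Observables}
For a bounded real function $F$ of $z$, define the weighted energy
\[
\mathcal H[F]=\int\frac{\hbar^2}{2m}\lra{\nabla b_x\Psi,F\nabla b_x\Psi}\,dx+\frac N2\iint V^N(x-y)\lra{b_xb_y\Psi,Fb_xb_y\Psi}\,dxdy.
\]
It is real. Below, $\n F_{C^2}$ refers to derivatives with respect to the $L^2$ norm.

\begin{proposition}\label{prop:generator}
Let $\Psi$ be admissible and $\hbar^{-1}\leq\ka_1\leq\ka$. Let $F$ be a smooth, real, compactly supported function of $\Pi_{\ka_1}z$. Then
\begin{equation}\label{equ:generator}
\lra{H\Psi,F\Psi}=N\mathcal H[F]+\EE\lra{E'(\psi),F'(\psi)}+O\big(\ka_1^{3/2}\hbar^{-2}\ka^{-1/4}\n F_{C^2}\big).
\end{equation}
In particular,
\begin{equation}\label{equ:weighted energy}
N^{-1}\re\lra{H\Psi,F\Psi}=\mathcal H[F]+O\big(N^{-1}\ka^3\n F_{C^2}\big).
\end{equation}
If $\ka_1\leq\delta^{-1}$, $F$ is $C^1$ in time and $\Psi$ solves \eqref{equ:N-body}, then
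\begin{equation}\label{equ:transport}
\frac d{dt}\EE F=\EE\,\cD F(t,\psi)+O\big(\delta\n F_{C^2}\big).
\end{equation}
\end{proposition}
\begin{proof}
We may assume $\n F_{C^2}=1$. By Fourier inversion, $F$ is a superposition of Weyl operators with a rapidly decaying weight. So $F\Psi$ lies in the form domain of $H$, and $[b_j,F]=N^{-1}\pa_{\ol z_j}F$. Put
\[
F_x=\sum_je_j(x)\pa_{\ol z_j}F=F'(\psi)(x),\qquad F_{xy}=\sum_{j,k}e_j(x)e_k(y)\pa_{\ol z_j}\pa_{\ol z_k}F.
\]
Then
\[
b_xF=Fb_x+\frac{F_x}N,\qquad b_xb_yF=Fb_xb_y+\frac{F_xb_y+F_yb_x}N+\frac{F_{xy}}{N^2}.
\]
With $\Phi(x,y)=\big(F_xb_y+F_{xy}/(2N)\big)\Psi$, it follows that
\[
\lra{H\Psi,F\Psi}-N\mathcal H[F]=-\int\frac{\hbar^2}{2m}\lra{b_x\Psi,\Delta_xF_x\Psi}\,dx+\iint NV^N\lra{b_xb_y\Psi,\Phi}\,dxdy.
\]

Bernstein's inequality gives $|\nabla^kF_x|\lesssim\ka_1^{k+3/2}$ and $|\nabla^kF_{xy}|\lesssim\ka_1^{k+3}$. Hence $\n\Phi_*\lesssim\ka^5$. We replace $NV^N$ by $U$ using Proposition \ref{prop:replacement}. Using $|U|\lesssim R^{-3}$, we then drop $F_{xy}/N$ and replace each $b$ by $z$ by means of \eqref{equ:b to z}. The total error is $O(\ka^{10}R^{1/2})$, and we arrive at
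\[
\EE\sum_\al\Big\langle-\frac{\hbar^2}{2m_\al}\Delta\psi_\al+\sum_\be(U_{\al\be}*|z_\be|^2)z_\al,\,F'(\psi)_\al\Big\rangle.
\]
By Sobolev's inequality,
\[
\n{z-\psi}_{L^3}+\sup_{|r|\leq2R}\n{z(\cdot+r)-z}_{L^3}\lesssim\ka^{-1/4}\n z_{H^{3/4}}.
\]
Together with \eqref{equ:U}, this yields
\begin{align*}
\big\|(U_{\al\be}*|z_\be|^2)z_\al-g_{\al\be}|\psi_\be|^2\psi_\al\big\|_{L^1}&\lesssim\ka^{-1/4}\n z_{H^{3/4}}\n z_{H^{1/2}}^2\\
&\lesssim\ka^{-1/4}\n z^{5/4}\n z_{H^1}^{7/4}.
\end{align*}
The expectation of the right side is $O(\ka^{-1/4}\hbar^{-2})$, by H\"older's inequality and Lemma \ref{lemma:z}. This proves \eqref{equ:generator}.

Estimate \eqref{equ:weighted energy} follows from Lemma \ref{lemma:z} and
\begin{equation}\label{equ:crude}
|\lra{E'(\psi),F'(\psi)}|\lesssim\ka_1^2\big(\n\psi+\n\psi^{3/2}\n\psi_{H^1}^{3/2}\big)\n F_{C^2}.
\end{equation}
For \eqref{equ:transport}, we use $\frac d{dt}\EE F=\EE\pa_tF-\frac2\hbar\im\lra{H\Psi,F\Psi}$, the definition \eqref{equ:D}, and $\ka^{-1/4}=\delta^8$.
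\end{proof}

\subsection{Lower Bound for the Weighted Energy}
Let $\Lambda=\ka^{1/20}$. For $h\in L^2$ we write $b^*(h)=\int h(y)b_y^*\,dy$. Define
\[
k_x(y)=N\nabla f(x-y)\psi(x)\psi(y),\qquad h_x=(1-\Pi_\ka)k_x,\qquad Y_x=\nabla\psi(x)+b^*(h_x).
\]
The modes above $\ka$ commute with $\psi$. So $b^*(h_x)$ is well defined, fiber by fiber, in the spectral representation of $\psi$. The vector $Y_x\Psi$ is the expected form of $\nabla b_x\Psi$: it is the gradient of the field plus the gradient of the pair correlation.

\begin{proposition}\label{prop:lower bound}
Let $\Psi$ be admissible. Let $0\leq G\leq1$ be a function of $\psi$ supported in $\{\n\psi_{H^1}\leq\Lambda\}$. Then
\[
\mathcal H[G^2]\geq\EE\big[G^2E(\psi)\big]+\int\frac{\hbar^2}{2m}\n{G(\nabla b_x-Y_x)\Psi}^2dx-C\ka^{-1/4}.
\]
\end{proposition}
\begin{proof}
We write $\approx$ for equality up to $O(\ka^{10}R^{1/2})$, and put $\Psi_2=b_xb_y\Psi$. On the support of $G$ we have $\n{\nabla^j\psi}_{L^\infty}\lesssim\ka^{j+1}$. By \eqref{equ:w}, the operators with kernels $k_x(y)$ and $h_x(y)$ then have norm $O(\ka^3R)$. Since $G\Psi$ has at most $N$ particles in the modes above $\ka$, and $\Pi_\ka$ has rank $O(\ka^3)$, we get
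\begin{equation}\label{equ:h small}
\n{b(h_x)G\Psi}_{L^2_x}\lesssim\ka^3R,\qquad G\,\n{k-h}_{L^2_{x,y}}\lesssim\ka^5R.
\end{equation}

We complete the square in both parts of the energy:
\begin{align*}
\n{G\nabla b_x\Psi}^2&=\n{G(\nabla b_x-Y_x)\Psi}^2+2\re\lra{\nabla b_x\Psi,G^2Y_x\Psi}-\n{GY_x\Psi}^2,\\
\n{G\Psi_2}^2&\geq2f(x-y)\re\lra{\Psi_2,G^2\psi(x)\psi(y)\Psi}-f(x-y)^2\,\EE\,G^2|\psi(x)\psi(y)|^2.
\end{align*}
The following computations hold for each species of $x$. The commutation relations, \eqref{equ:h small} and $\n{h_x}\leq\n{k_x}$ give
\begin{align*}
\int\n{GY_x\Psi}^2dx&\approx\EE\,G^2\int\big(|\nabla\psi(x)|^2+N^{-1}\n{h_x}^2\big)dx\\
&\leq\EE\,G^2\Big(\int|\nabla\psi|^2+N\iint|\nabla f|^2|\psi(x)\psi(y)|^2\Big).
\end{align*}
By an integration by parts and \eqref{equ:b to z},
\[
\int\lra{\nabla b_x\Psi,G^2\nabla\psi(x)\Psi}\,dx\approx\EE\,G^2\int|\nabla\psi|^2.
\]
By \eqref{equ:h small},
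\begin{align*}
\int\lra{\nabla b_x\Psi,G^2b^*(h_x)\Psi}\,dx&\approx\iint\lra{\nabla_x\Psi_2,G^2k_x(y)\Psi}\,dxdy\\
&\approx-\iint N\Delta f(x-y)\lra{\Psi_2,G^2\psi(x)\psi(y)\Psi}\,dxdy.
\end{align*}
In the last step we integrated by parts in $x$ and dropped the term containing $N\nabla w\cdot\nabla\psi(x)$. One more integration by parts bounds that term by $\ka^5N\n w_{L^2}$, which is small by \eqref{equ:w}.

We collect these terms and symmetrize in $x,y$, using $1/m_\al+1/m_\be=1/\mu_{\al\be}$. Besides the kinetic part of $\EE[G^2E(\psi)]$ and the square in the statement, we are left with $A-B$, where
\begin{align*}
A&=\re\iint U(x-y)\lra{\Psi_2,G^2\psi(x)\psi(y)\Psi}\,dxdy,\\
B&=\frac N2\,\EE\,G^2\iint\Big(\frac{\hbar^2}{2\mu}|\nabla f|^2+V^Nf^2\Big)(x-y)\,|\psi(x)\psi(y)|^2dxdy.
\end{align*}
The kernel in $B$ is nonnegative and supported in $|x-y|\leq2R$. So \eqref{equ:U} gives $B\approx\EE[G^2I(\psi)]$. By \eqref{equ:b to z},
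\[
A\approx\re\EE\,G^2\iint U(x-y)\,(\ol z\psi)(x)\,(\ol z\psi)(y)\,dxdy.
\]
On the support of $G$,
\[
\n{(\ol z-\ol\psi)\psi}\lesssim\ka^{-1/2}\Lambda\n z_{H^1},\qquad\n{\ol z\psi}+\n{\ol\psi\psi}\lesssim\Lambda\n z_{H^1}.
\]
Replacing $z$ by $\psi$ thus costs $O(\ka^{-1/2}\Lambda^2\hbar^{-2})=O(\ka^{-1/4})$. By \eqref{equ:U}, $A=2\EE[G^2I(\psi)]+O(\ka^{-1/4})$, and the proposition follows.
\end{proof}

\begin{corollary}\label{cor:energy}
Let $e\lesssim1$, and let $\Psi$ be a normalized $N$-particle vector in the range of $1(H\leq Ne)$. Then $\PP\big(E(\psi)>e+\delta\big)\lesssim\delta^2$.
\end{corollary}
\begin{proof}
By Lemma \ref{lemma:z},
\begin{equation}\label{equ:markov}
\PP\big(\n\psi_{H^1}>\Lambda/2\big)\lesssim\hbar^{-2}\Lambda^{-2}\leq\delta^2.
\end{equation}
It is therefore enough to prove $\n{G\Psi}\lesssim\delta$ for
\[
G=\Big(1-\chi\big(2(E(\psi)-e)/\delta\big)\Big)\,\chi\big(4\n\psi_{H^1}^2/\Lambda^2\big).
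\]
This function satisfies $\n{G^2}_{C^2}\lesssim\ka^{10}$, and $E(\psi)\geq e+\delta/2$ on its support.

Split $\Psi=\sum_j\Psi_j$ into $O(\delta^{-4})$ spectral pieces of $H/N$ of width $\delta^4$. Each normalized piece is admissible. By Proposition \ref{prop:lower bound}, \eqref{equ:weighted energy} and $\ka^{-1/4}=\delta^8$,
\begin{align*}
\Big(e+\frac\delta2\Big)\n{G\Psi_j}^2&\leq N^{-1}\re\lra{H\Psi_j,G^2\Psi_j}+C\delta^8\n{\Psi_j}^2\\
&\leq e\n{G\Psi_j}^2+\delta^4\n{\Psi_j}\n{G\Psi_j}+C\delta^8\n{\Psi_j}^2.
\end{align*}
Hence $\n{G\Psi_j}\lesssim\delta^3\n{\Psi_j}$. Since $\sum_j\n{\Psi_j}\lesssim\delta^{-2}$, we obtain $\n{G\Psi}\lesssim\delta$.
\end{proof}

\section{Strong Convergence of the Densities and Currents}\label{section:convergence}

We first show that the $N$-body flow follows every stable solution of \eqref{equ:GP}.

\begin{proposition}\label{prop:transfer}
Let $\phi$ be $n$-stable on $[0,T]$, and let $k\geq1$. There is $K$, depending only on $n$ and $k$, with the following property. If $N\geq\hbar^{-K}$ and $\Psi(0)$ satisfies $(a)$, $(b)$ with $\phi^{in}=\phi(0)$, then for $t\in[0,T]$,
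\begin{equation}\label{equ:transfer}
\Tr\big|\gamma_{N,\al}-|\phi_\al\rangle\langle\phi_\al|\big|+\Big\|J_{N,\al}-\frac\hbar{m_\al}\im(\ol{\phi_\al}\nabla\phi_\al)\Big\|_{L^1}\lesssim\hbar^k.
\end{equation}
\end{proposition}
\begin{proof}
We shall choose $M$ depending only on $n$ and $k$. We then take $K=128000M$, so that \eqref{equ:scales} holds. In Steps 1--3 the potentials are truncated as in Section \ref{section:two-body}, which preserves $(b)$. Put $E_0=E(\phi(0))$, and note that $E_0\lesssim1$.\smallskip

\textbf{Step 1. Energy cutoff.} At $t=0$, condition $(a)$ and \eqref{equ:b to psi} show that $\EE|\psi_\al\rangle\langle\psi_\al|$ is within $O(\ka^{-1/2})$ of $|\phi_\al\rangle\langle\phi_\al|$ in trace norm. By \eqref{equ:b to z}, we also have $\EE\n{\psi_\al}^4\leq(N_\al/N)^2+O(\ka^{-1/2})$. So $\n{\psi_\al}^2-\n{\phi_\al}^2$, and the component of $\psi_\al$ orthogonal to $\phi_\al$, both have mean square $O(\ka^{-1/2})$. Therefore
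\begin{equation}\label{equ:initial}
\EE\dist_0(\psi)^2\lesssim\delta^{16},\qquad\PP\big(\dist_0(\psi)>\delta^2\big)\lesssim\delta^{12}.
\end{equation}
By \eqref{equ:E lower}, it follows that $\PP(E(\psi)\leq E_0-\delta)\lesssim\delta^{12}$.

Let $\mathsf h=H/N-E_0$ and $\Psi_-=1(\mathsf h\leq-2\delta)\Psi(0)$. Corollary \ref{cor:energy}, applied to the normalization of $\Psi_-$, gives
\begin{align*}
\n{\Psi_-}^2=\lra{\Psi(0),\Psi_-}&\leq\n{1(E(\psi)\leq E_0-\delta)\Psi(0)}\n{\Psi_-}+\n{1(E(\psi)>E_0-\delta)\Psi_-}\\
&\lesssim\delta\n{\Psi_-}.
\end{align*}
Since $\mathsf h\geq-E_0$, the negative part of $\mathsf h$ has expectation $O(\delta)$. By $(b)$, so does the positive part. Markov's inequality then yields
\[
\big\langle\Psi(0),(1+H/N)\,1(\mathsf h>\delta^{1/2})\Psi(0)\big\rangle\lesssim\delta^{1/2}.
\]

We replace $\Psi$ by the normalization of $1(\mathsf h\leq\delta^{1/2})\Psi$. At all times, this changes $\gamma_{N,\al}$ in trace norm and $J_{N,\al}$ in $L^1$ by $O(\delta^{1/4})$. The new solution is admissible. With $e=E_0+2\delta^{1/2}$, Corollary \ref{cor:energy} and \eqref{equ:initial} give
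\begin{equation}\label{equ:prepared}
\PP\big(E(\psi)>e\big)\lesssim\delta^2\ \text{ for all }t,\qquad\PP\big(\dist_0(\psi)>\delta^2\big)\lesssim\delta^{1/2}\ \text{ at }t=0.
\end{equation}

\textbf{Step 2. The barrier.} Let $\cM$ be defined by \eqref{equ:M} with this $e$, and let $\ve$ be as in Lemma \ref{lemma:M}. Put $\ka_1=\hbar^{-2}\ve^{-1}$ and $\lambda'=2\lambda+2$, so that $e^{\lambda'T}\lesssim\hbar^{-2n}$. Let $s=3n+2n_1+4k+1$ and
\[
F(t,\psi)=\chi\big(\hbar^{-s}e^{-\lambda't}\cM(t,\psi)\big)\,\chi\big(\ve^{-2}\dist_t(\Pi_{\ka_1}\psi)^2\big).
\]
Note that $\dist_t(\psi)^2=\n\psi^2+\n\phi^2-2\sum_\al|\lra{\phi_\al,\psi_\al}|$ is smooth where it is small. So $F$ is a smooth compactly supported function of $\Pi_{\ka_1}\psi$, and
\[
\n F_{C^2}+|\pa_tF|\leq\hbar^{-C}.
\]
Here and in the rest of this step, the exponent $C$ depends on $n$ and $k$ but not on $M$. We take $M$ so large that $\ka_1\leq\delta^{-1}$.

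Suppose that $(t,\psi)$ lies in the support of $F$ and that $E(\psi)\leq e$. Then $\n{\psi-\Pi_{\ka_1}\psi}\lesssim(\hbar\ka_1)^{-1}=\hbar\ve$, and so $\dist_t(\psi)\leq3\ve$. Moreover, $\cM\lesssim\hbar^{s-2n}$. By \eqref{equ:M coercive},
\begin{equation}\label{equ:close}
\psi=e^{i\theta}(\phi(t)+\eta),\qquad\n\eta_{H^1}\leq\hbar^{2k}\ve.
\end{equation}
It follows that $\dist_t(\Pi_{\ka_1}\psi)<\ve$. So the second factor of $F$ equals one near $(t,\psi)$. Since $\chi'\leq0$, inequality \eqref{equ:M gronwall} shows that
\[
\cD F\geq-O(\hbar^\infty)\qquad\text{on }\{E(\psi)\leq e\}.
\]

On the complementary event we use \eqref{equ:crude}, \eqref{equ:prepared}, Lemma \ref{lemma:z} and H\"older's inequality with exponents $8,8,4/3$. They give
\[
\EE\big[1(E(\psi)>e)\,|\cD F|\big]\leq\hbar^{-C}\delta^{1/4}.
\]
By \eqref{equ:transport}, we conclude that $\frac d{dt}\EE F\geq-\hbar^{-C}\delta^{1/4}$.

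If $\dist_0(\psi)\leq\delta^2$, then $\cM(0,\psi)\leq2\delta^{1/2}+\hbar^{-C}\delta^2$, and so $F(0,\psi)=1$ when $M$ is large. By \eqref{equ:prepared}, $\EE F\geq1-O(\delta^{1/2})$ at $t=0$. For $M$ large we therefore have $\EE F\geq1-\delta^{1/8}$ on $[0,T]$. Hence the event
\[
\cG=\{F(t,\psi)>0,\ E(\psi)\leq e\}
\]
satisfies $\PP(\cG^c)\lesssim\delta^{1/8}$, and \eqref{equ:close} holds on it. We finally require $\delta^{1/32}\leq\hbar^{2k}$.\smallskip

\textbf{Step 3. Density matrices and currents.} By \eqref{equ:b to psi} and the fourth moment bound in Lemma \ref{lemma:z},
\begin{equation}\label{equ:b on G}
\n{(b_x-1_\cG\psi(x))\Psi}_{L^2_x}\lesssim\delta^{1/32}\leq\hbar^{2k}.
\end{equation}
So $\gamma_{N,\al}$ is within $O(\hbar^{2k})$ of $\EE[1_\cG|\psi_\al\rangle\langle\psi_\al|]$ in trace norm. With \eqref{equ:close}, this bounds the first term in \eqref{equ:transfer}.

For the current, take $G=\chi(4\n\psi_{H^1}^2/\Lambda^2)$, which equals one on $\cG$. By \eqref{equ:weighted energy} and \eqref{equ:markov}, $\mathcal H[G^2]\leq e+C\delta$. By \eqref{equ:E lower}, \eqref{equ:close} and $E\geq0$, we have $\EE[G^2E(\psi)]\geq E_0-C\hbar^{2k}$. Proposition \ref{prop:lower bound} thus gives
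\begin{equation}\label{equ:gradient}
\hbar\,\n{1_\cG(\nabla b_x-Y_x)\Psi}_{L^2_x}\lesssim\hbar^k.
\end{equation}
Now $J_N(x)=\frac\hbar m\im\lra{b_x\Psi,\nabla b_x\Psi}$. We apply \eqref{equ:b on G} in the first slot and then \eqref{equ:gradient} in the second. Up to $O(\hbar^k)$ in $L^1$, the current equals
\[
\frac\hbar m\EE\big[1_\cG\im(\ol\psi\nabla\psi)(x)\big]+\frac\hbar m\im\lra{\psi(x)b(h_x)1_\cG\Psi,\Psi}.
\]
The second term is $O(\ka^4R)$ in $L^1$ by \eqref{equ:h small}. By \eqref{equ:close}, the first is $\frac\hbar m\im(\ol\phi\nabla\phi)+O(\hbar^k)$ in $L^1$.\smallskip

\textbf{Step 4. Unbounded potentials.} Fix $N$ and $\hbar$, and let $H_j$ be the Hamiltonian with potentials $\min\{V_{\al\be},j\}$. Its form increases to that of $H$. By the monotone convergence theorem for forms \cite{Sim78}, the resolvents converge strongly on the closure of the form domain of $H$. Hence $e^{-itH_j/\hbar}\Psi(0)\to\Psi(t)$ in $L^2$. The energy bound gives weak convergence in $H^1$. So the density matrices converge in trace norm, and the currents converge as distributions. The bound \eqref{equ:transfer} is uniform in large $j$, and it passes to the limit.
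\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
We apply Proposition \ref{prop:transfer} with $n=10$ and $k=14$ to the function $\phi$ of Proposition \ref{prop:stable}, which satisfies $\phi(0)=\phi^{in}$. The resulting $K$ is an absolute constant. By Lemma \ref{lemma:WKB},
\[
|\phi_\al|^2=\rho_\al+O(\hbar^2),\qquad\frac\hbar{m_\al}\im(\ol{\phi_\al}\nabla\phi_\al)=\rho_\al u_\al+O(\hbar^2).
\]
This proves the estimate on the current.

For the density, \eqref{equ:transfer} gives $\n{\rho_{N,\al}-|\phi_\al|^2}_{L^1}\lesssim\hbar^{14}$. The kinetic energy bound gives $\n{\rho_{N,\al}}_{L^3}\lesssim\n{\sqrt{\rho_{N,\al}}}_{H^1}^2\lesssim\hbar^{-2}$. By interpolation,
\[
\n{\rho_{N,\al}-|\phi_\al|^2}_{L^2}\lesssim(\hbar^{14})^{1/4}(\hbar^{-2})^{3/4}=\hbar^2,
\]
and \eqref{equ:main estimate} follows.
\end{proof}

\section{Mutual Friction above the Critical Velocity}\label{section:friction}

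Let $(\rho,u)$ be as in Theorem \ref{thm:friction}, with phases $S_\al$. For $\mathbf k\in\R^3\setminus\{0\}$, we look for a solution of \eqref{equ:GP} of the form
\begin{equation}\label{equ:ansatz}
\phi_\al=\sqrt{\rho_\al}\,e^{iS_\al/\hbar}\big(1+\xi_\al(\tau,y)\big),\qquad\tau=\frac t\hbar+\mathrm{const},\qquad y=\frac{\mathbf k\cdot x}\hbar\in\R/2\pi\Z.
\end{equation}
With $d_\al=|\mathbf k|^2/(2m_\al)$, the equation for $\xi$ is independent of $\hbar$:
\begin{equation}\label{equ:xi}
i(\pa_\tau+\mathbf k\cdot u_\al\,\pa_y)\xi_\al=-d_\al\pa_y^2\xi_\al+\sum_\be g_{\al\be}\rho_\be\big(2\re\xi_\be+|\xi_\be|^2\big)(1+\xi_\al).
\end{equation}

\begin{lemma}\label{lemma:unstable}
There are $\mathbf k\in2\pi\mathbb Q^3\setminus\{0\}$, $\sigma>0$, $\tau_*\in\R$ and a smooth solution of \eqref{equ:xi} on $(-\infty,\tau_*]$ such that $|\xi|\leq1/2$, the function $\xi$ and all its derivatives are $O(e^{\sigma\tau})$, and
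\[
\int\im(\ol{\xi_1}\pa_y\xi_1)(\tau_*,y)\,dy\neq0.
\]
\end{lemma}
\begin{proof}
Write \eqref{equ:xi} as $\pa_\tau\xi=\mathcal A\xi+\mathcal B(\xi)$, where $\mathcal A$ is real linear and $\mathcal B$ is a polynomial vanishing to second order. Put $\Omega_\al=\omega-\mathbf k\cdot u_\al$. The linear equation has the solution
\[
\xi^{lin}_\al=\re\big(A_\al e^{i(y-\omega\tau)}\big)+i\re\big(-id_\al^{-1}\Omega_\al A_\al e^{i(y-\omega\tau)}\big)
\]
precisely when
\begin{equation}\label{equ:eigen}
\Omega_\al^2A_\al=d_\al^2A_\al+2d_\al\sum_\be g_{\al\be}\rho_\be A_\be.
\end{equation}
A nonzero $A$ exists if and only if
\[
\prod_\al\big(\Omega_\al^2-c_\al^2|\mathbf k|^2-d_\al^2\big)=\Gamma c_1^2c_2^2|\mathbf k|^4.
\]
In the variable $\lambda=\omega/|\mathbf k|$, this equation tends to \eqref{equ:characteristic} as $|\mathbf k|\to0$. By Lemma \ref{lemma:critical}, it has a root with $\im\omega>0$ for a nonempty open set of $\mathbf k$. We choose $\mathbf k\in2\pi\mathbb Q^3$ in this set.

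The linear flow preserves each pair of Fourier modes $\pm j$. It also conserves
\[
\sum_\al\rho_\al\int\big(d_\al|\pa_y\xi_\al|^2+\mathbf k\cdot u_\al\im(\ol{\xi_\al}\pa_y\xi_\al)\big)+2\sum_{\al,\be}g_{\al\be}\rho_\al\rho_\be\int\re\xi_\al\re\xi_\be.
\]
On the modes $\pm j$ with $j$ large, this is comparable to $j^2\n\xi^2$, so the flow is uniformly bounded there. The zero mode grows at most linearly. Thus the largest exponential growth rate $\sigma>0$ is attained at some $j\geq1$. Replacing $\mathbf k$ by $j\mathbf k$, we may assume that $j=1$ and $\im\omega=\sigma$. Then $\n{e^{\tau\mathcal A}}_{H^s\to H^s}\lesssim e^{3\sigma\tau/2}$ for $\tau\geq0$.

For each $s\geq1$, the equation
\[
\xi(\tau)=\xi^{lin}(\tau)+\int_{-\infty}^\tau e^{(\tau-\tau')\mathcal A}\mathcal B(\xi(\tau'))\,d\tau'
\]
is solved by contraction in the norm $\sup_\tau e^{-\sigma\tau}\n\xi_{H^s}$, on a half-line of sufficiently negative times. By uniqueness and persistence of regularity, the $H^1$ solution is smooth on its whole half-line. It satisfies $\xi=\xi^{lin}+O(e^{2\sigma\tau})$ in every $H^s$. Consequently,
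\[
\frac1{2\pi}\int\im(\ol{\xi_1}\pa_y\xi_1)\,dy=d_1^{-1}\re\Omega_1\,|A_1|^2e^{2\sigma\tau}+O(e^{3\sigma\tau}).
\]

It remains to check that the coefficient is nonzero. Since $g_{12}>0$, equation \eqref{equ:eigen} forces both $A_1\neq0$ and $A_2\neq0$. Multiply \eqref{equ:eigen} by $\rho_\al\ol{A_\al}/d_\al$ and sum over $\al$. By \eqref{equ:miscible}, we find that $\sum_\al\rho_\al d_\al^{-1}\Omega_\al^2|A_\al|^2$ is real and positive. If $\re\Omega_1=0$, the vanishing of its imaginary part gives $\re\Omega_2=0$. Then $\Omega_1^2=\Omega_2^2=-\sigma^2$, which contradicts positivity. So any sufficiently negative $\tau_*$ has the required properties.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:friction}}]
Let $1/\hbar$ run through the integers for which $\mathbf k/\hbar$ and $m_\al u_\al/\hbar$ lie in $2\pi\Z^3$. Given $K$, set
\[
t_\hbar=(K+1)\sigma^{-1}\hbar|\log\hbar|,
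\]
and define $\phi$ on $[0,t_\hbar]$ by \eqref{equ:ansatz}, with $\tau=\tau_*+(t-t_\hbar)/\hbar$.

This is an exact solution of \eqref{equ:GP}, with $|\phi_\al|\gtrsim1$. Take $\Theta=0$ in Definition \ref{def:stable}. Then
\[
Q=E_2\gtrsim\hbar^2\n{\nabla\eta}^2+\n\eta^2,\qquad\dot Q=\pa_tE_2\leq C\hbar^{-1}Q.
\]
Since $e^{Ct_\hbar/\hbar}$ is a power of $1/\hbar$, the family $\phi$ is $n$-stable for some $n$ depending on $K$.

The mass is conserved, and letting $\tau\to-\infty$ shows that $\n{\phi_\al}^2=\rho_\al$. Let $\Psi(0)$ be the state that Lemma \ref{lemma:data} associates with $\phi(0)$. If $N\geq\hbar^{-K'}$ with $K'$ large, then Proposition \ref{prop:transfer} applies with $k=1$. At $t=0$ we have $|\xi|+|\pa_y\xi|\lesssim\hbar^{K+1}$. So $\Psi(0)$ also satisfies $(a)$ and $(b)$ for the constant solution, with the given exponent $K$. Finally, \eqref{equ:transfer} gives
\[
\int_{\T^3}J_{N,1}(t_\hbar)\,dx=\rho_1u_1+\frac{\rho_1\mathbf k}{2\pi m_1}\int\im(\ol{\xi_1}\pa_y\xi_1)(\tau_*,y)\,dy+O(\hbar).
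\]
By Lemma \ref{lemma:unstable}, the middle term on the right is a nonzero vector independent of $\hbar$, $N$ and $K$.
\end{proof}

\appendix
\section{Well-Prepared Initial Data}\label{section:data}

We use the usual Jastrow trial state; see \cite{LSSY05} for such constructions.

\begin{lemma}\label{lemma:data}
Suppose that $|\phi|+\hbar|\nabla\phi|\lesssim1$, $\n{\phi_\al}\gtrsim1$ and $\n{\phi_1}^2+\n{\phi_2}^2=1$. For $N\geq\hbar^{-12}$ there are $N_1+N_2=N$ and a normalized state $\Psi$ such that
\[
\Tr\big|\gamma_{N,\al}-|\phi_\al\rangle\langle\phi_\al|\big|\lesssim\hbar^{-1}N^{-1/6},\qquad N^{-1}\lra{\Psi,H\Psi}\leq E(\phi)+C\hbar^{-1}N^{-1/6}.
\]
\end{lemma}
\begin{proof}
Choose $N_\al=N\n{\phi_\al}^2+O(1)$. Define $f$ and $w$ by \eqref{equ:f}, now with the original potentials and with $R=N^{-2/3}$. The bounds \eqref{equ:w} and the energy identity in \eqref{equ:U} remain valid. Let
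\[
\Phi=\prod_i\frac{\phi_{\al(i)}(x_i)}{\n{\phi_{\al(i)}}},\qquad\widetilde\Psi=\Phi\prod_{i<j}f_{ij},\qquad f_{ij}=f_{\al(i)\al(j)}(x_i-x_j).
\]
Since $0\leq1-\prod f_{ij}^2\leq2\sum(1-f_{ij})$, we have
\[
\n{\widetilde\Psi-\Phi}^2\leq1-\n{\widetilde\Psi}^2\lesssim N^2\ell R^2=\hbar^{-2}N^{-1/3}.
\]
This gives the first claim for $\Psi=\widetilde\Psi/\n{\widetilde\Psi}$.

For the energy, we use
\[
|\nabla_{x_i}\widetilde\Psi|\leq|\nabla_{x_i}\Phi|+|\Phi|\sum_{j\neq i}|\nabla f_{ij}|,\qquad|\widetilde\Psi|\leq f_{ij}|\Phi|.
\]
After squaring, the cross terms contribute $O(\hbar^{-1}R+\hbar^{-2}R^2)$ per particle, by \eqref{equ:w}. By \eqref{equ:U}, the diagonal terms and the potential energy contribute at most $E(\phi)+O(\hbar^{-1}R+\ell/R)$ per particle. Dividing by $\n{\widetilde\Psi}^2$ proves the second claim.
\end{proof}

\end{document}
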